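\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Selection of Saffman--Taylor Fingers]
{Instability of Wide Saffman--Taylor Fingers\\ and the Two-Thirds Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darcy flow of two incompressible fluids in a planar capillary is considered in the Rayleigh--Taylor unstable regime, with surface tension $\eps$ and arbitrary viscosity ratio. The main result is that every convex steady finger whose relative width $\lambda$ exceeds $1/2$ by a fixed amount is linearly unstable for small $\eps$. It has at least $c\,\eps^{-1/2}$ eigenvalues with growth rate at least of order $(2\lambda-1)^{3/4}\eps^{-1/2}$. In addition, the exact range of surface tensions admitting a convex finger is determined, and throughout this range fingers are constructed for which $\lambda-1/2$ is comparable to $\eps^{2/3}$. The proofs use neither exponential asymptotics nor numerical input.
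\end{abstract}

\maketitle

\section{Introduction}

If a fluid in a porous medium or a Hele-Shaw cell lies above a lighter one, or is pushed by a less viscous one, a flat interface between them tends to break up. Pr\"uss, Simonett and Wilke \cite{PSW} located the onset of this instability for compressible fluids in a capillary. Without phase transition it occurs at $\sigma\mu_1=\gamma[\![\varrho]\!]$, where $\sigma$ is the surface tension, $\gamma$ gravity, $[\![\varrho]\!]$ the density jump, and $\mu_1$ the first positive Neumann eigenvalue of the cross section. The experiments of Saffman and Taylor \cite{ST} show what the instability leads to in a long cell: a single finger, whose width is about half that of the cell if surface tension is small. Without surface tension, however, there is an exact finger
\begin{equation}\label{ST}
x=(1-\lambda)\log\cos(y/\lambda)
\end{equation}
in the channel $|y|<\pi/2$ for every relative width $\lambda\in(0,1)$. The selection problem is to explain the value $1/2$.

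The accepted explanation has two parts. The first is that a surface tension $\eps>0$ leaves only discrete widths $\lambda_n\approx 1/2+C_n\eps^{2/3}$. This was found numerically in \cite{MS,VB} and by asymptotics beyond all orders in \cite{CDHPP,HL,Shr}. It does not single out $1/2$, since these widths become dense in $[1/2,1]$ as $\eps\to0$, see \cite{Cha}. The second part is that the wider fingers are unstable. This rests on the computations and formal arguments in \cite{BPS,KL,Tan}.

The rigorous literature deals with the first part. Su \cite{Su} obtained fingers by a homotopy argument, without determining their limiting width. Within a class of perturbations of \eqref{ST}, Tanveer and Xie \cite{TX} excluded fingers of fixed width $\lambda<1/2$ for small $\eps$. In \cite{XT} they reduced existence near $\lambda=1/2$ to the vanishing of a Stokes constant, whose zeros were taken from earlier calculations. Stability theorems are available for nearly circular or spherical bubbles \cite{GGPS,GGHPS,YT}. We know of no rigorous result on the spectrum of a finger with surface tension. The purpose of this paper is to prove the instability of wide fingers, and to give an unconditional proof of the exponent $2/3$.

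We use the model of \cite{PSW} without phase transition and with constant densities. Let $\Omega=\RR\times(-\ell,\ell)$, with the first coordinate $x$ pointing upwards, so that $\mu_1=(\pi/2\ell)^2$. An interface $\Gamma$ separates the lower phase $\Omega_1$ from the upper phase $\Omega_2$. Its normal $n$ points into $\Omega_2$, its normal velocity is $V_\Gamma$, and its curvature $\kappa$ is nonnegative if $\Omega_1$ is convex. The velocities and pressures obey
\begin{equation*}
\begin{aligned}
u_j=-k_j(\nabla p_j+\gamma\varrho_j{\sf e}_1),\quad {\rm div}\,u_j&=0&&\text{in }\Omega_j,\\
V_\Gamma=u_1\cdot n=u_2\cdot n,\quad p_1-p_2&=\sigma\kappa&&\text{on }\Gamma,
\end{aligned}
\end{equation*}
and the walls are impermeable. Let $V$ be the mean vertical velocity, which vanishes in a closed capillary. We set $m=k_2/k_1$ and assume
$$\Theta:=\gamma(\varrho_2-\varrho_1)+V(1/k_2-1/k_1)>0 .$$
The one-phase problem $m=0$ is included; in this case all equations in $\Omega_1$ are omitted.

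In a frame moving with speed $U$, put $\Theta_U=\gamma(\varrho_2-\varrho_1)+U(1/k_2-1/k_1)$. We measure lengths in units of $2\ell/\pi$ and velocities in units of $k_2\Theta_U$, and write the relative velocities as $-\nabla\phi_j$. With $\eps=\sigma\mu_1/\Theta_U$, and now $\ell=\pi/2$, the problem becomes
\begin{equation}\label{evol}
\begin{aligned}
&\Delta\phi_j=0\ \text{ in }\Omega_j,\qquad \partial_y\phi_2=0\ \text{ on }\partial\Omega,\\
&V_\Gamma=-\partial_n\phi_1=-\partial_n\phi_2,\qquad \eps\kappa=x+m\phi_1-\phi_2\ \text{ on }\Gamma .
\end{aligned}
\end{equation}
By a {\em convex finger of width} $\lambda\in(0,1)$ we mean a smooth steady solution, symmetric in $y$, with the following properties. The set $\Omega_1$ is convex, has its tip at the origin, and is asymptotic to the strip $|y|<\lambda\pi/2$ as $x\to-\infty$. Moreover $\phi_1=0$, and $\phi=\phi_2$ satisfies
\begin{equation}\label{far}
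\nabla\phi\to{\sf e}_1,\ \ \kappa\to0\ \text{ as }x\to-\infty,\qquad
\nabla\phi\to(1-\lambda){\sf e}_1\ \text{ as }x\to\infty .
\end{equation}
This is the problem of McLean and Saffman \cite{MS}. The last condition says $U-V=(1-\lambda)k_2\Theta_U$. Hence $\eps$ is related to the physical parameters by
\begin{equation}\label{Sigma}
\Sigma:=\frac{\sigma\mu_1}{\Theta}=\frac{\eps}{\lambda+(1-\lambda)m}.
\end{equation}

The main result is Theorem \ref{instab}. If $\lambda-1/2$ is bounded away from zero from below and $\eps$ is small, then the linearization of \eqref{evol} at any convex finger has at least $c\,\eps^{-1/2}$ eigenvalues $\Lambda$ with
$$\re\Lambda>(1-\tau)\,\frac{2}{3\sqrt3}\,\frac{(2\lambda-1)^{3/4}}{(1+m)\sqrt\eps}.$$
Here $\tau>0$ is arbitrary. Closeness to \eqref{ST} is not assumed, and $\lambda$ may tend to $1$. Consequently,
$$\limsup_{\eps\to0}\lambda\le 1/2\quad\text{for every family of linearly stable convex fingers.}$$

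Theorem \ref{exist} provides fingers whose width does tend to $1/2$. It states that a convex finger exists if and only if
$$\Sigma<\eps_c:=\frac{\pi^2}{2I^2}\approx3.44,\qquad I:=\int_0^{\pi/2}\sqrt{\sin\theta}\,d\theta,$$
and that for each such $\Sigma$ there is one with $c\,\eps^{2/3}\le\lambda-1/2\le4\eps^{2/3}$. The threshold for the flat interface is $\Sigma=1$, so fingers also exist in a range where the flat interface is stable. The limiting static meniscus which determines $\eps_c$ appears in the formal analysis \cite{DH}; see also \cite{Alm}.

We do not prove that the fingers of Theorem \ref{exist} are unique or stable. Nor do we construct the higher branches of \cite{VB}; Theorem \ref{instab} applies to whatever convex fingers exist. For widths below $1/2$ we refer to \cite{TX}.

Instability cannot be proved by exhibiting growing wave packets. These occur near the tip for every $\lambda$, and are then swept into the tail \cite{Ben}. Instead we compute the semiclassical limit of a Fredholm determinant far to the right of the spectrum. If there were few unstable eigenvalues, this limit would extend holomorphically to the left. But its continuation has a singularity on the positive axis when $\lambda>1/2$. The idea that an analytic singularity of a phase space integral forces many eigenvalues is borrowed from Sj\"ostrand's work on resonances \cite{Sj}. For existence we continue the normal of $\Gamma$ holomorphically, as in \cite{CDHPP}, but all the way to the wall. There a sign condition turns out to be invariant under homotopy.

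\subsection{Notations}
We identify $(x,y)$ with $z=x+iy$. The arc length $s$ on $\Gamma$ vanishes at the tip and increases with $y$. We write $n=N=e^{i\alpha}$ with $|\alpha|\le\pi/2$, so that $\alpha_s=\kappa$ and $dy=\cos\alpha\,ds$. Furthermore,
$$h=\sqrt\eps,\quad \beta=2\lambda-1,\quad d=(1-\lambda)\pi/2,\quad q=\partial_s\phi,\quad G=x-\phi .$$
The disc of radius $r$ about $P$ is $B(P,r)$, and $C^{1/2}_h$ is the H\"older norm with lengths measured in units of $h$. Sections 3 and 4 are independent of each other, and notation introduced in either is local to it.

\section{The Geometry of Steady Fingers}

Let a convex finger be given. The function $G$ is harmonic in $\Omega_2$, satisfies the Neumann condition on the walls, and
\begin{equation}\label{G}
G=\eps\kappa,\qquad \partial_nG=\cos\alpha,\qquad \eps\kappa_s=-\sin\alpha-q\qquad\text{on }\Gamma .
\end{equation}
By \eqref{far} and the maximum principle, $G\ge0$. Let $\psi$ be the harmonic conjugate of $\phi$ which vanishes on $\Gamma$. It vanishes on the axis and equals $\pm d$ on the walls. Hence $0\le\psi\le d$ for $y\ge0$, and $q=-\partial_n\psi\le0$ for $s\ge0$.

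\medskip\noindent
{\bf (a) Curvature.} From \eqref{G} we get
\begin{equation}\label{pend}
\partial_s(\eps\kappa^2/2-\cos\alpha)=-q\kappa .
\end{equation}
Integration from $s=\infty$, together with symmetry, gives
\begin{equation}\label{curv}
\eps\kappa^2\le2\cos\alpha .
\end{equation}
Thus $\lambda\pi/2=\int_0^\infty\cos\alpha\,ds\ge I\sqrt{\eps/2}$, that is,
\begin{equation}\label{nec}
\eps\le\lambda^2\eps_c .
\end{equation}
By \eqref{curv} and Blaschke's rolling theorem, every point of $\Gamma$ is touched by a disc of radius $h/\sqrt2$ contained in $\Omega_1$.

\medskip\noindent
{\bf (b) Thickness of the films.} We claim that $d\ge c_0h$ for small $h$, with an absolute constant $c_0>0$. Otherwise there are fingers with $h\to0$ and $d/h\to0$. Let $s_0>0$ be a point at distance $r=\sqrt{dh}$ from the upper wall, and let $\alpha_0=\alpha(s_0)$. Then
$$1-\sin\alpha_0=\int_{s>s_0}\kappa\,dy\le\sqrt2\,r/h\to0 .$$
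For $0\le s\le s_0$, a logarithmic barrier around a tangent disc of radius $r/3$ in $\Omega_1$ gives $|q|=|\nabla\psi|\le Cd/r\to0$. By \eqref{pend} and the concavity of the cosine, we eventually have
$$\eps\kappa^2/2\ge\cos\alpha-\cos\alpha_0-o(1)(\alpha_0-\alpha)\ge(\alpha_0-\alpha)/2\quad\text{on }[0,s_0].$$
As $\kappa_s(s_0)<0$ by \eqref{G}, we have $\alpha<\alpha_0$ on $[0,s_0)$. Hence $s_0=\int d\alpha/\kappa\le Ch$. This contradicts $\pi/2\le r+s_0$.

\medskip\noindent
{\bf (c) Regularity on the scale $h$.} Let $\rho=\min\{c_0,1/2\}h/10$ and $P\in\Gamma$. The disc $B(P,3\rho)$ does not meet the walls, and in it $\Gamma$ is a single graph with curvature at most $\sqrt2/h$. For harmonic functions $\Phi$ we therefore have the uniform Schauder estimate
\begin{equation}\label{schauder}
|\nabla\Phi|_{C^{1/2}_h(\Omega_2\cap B(P,\rho/4))}\le
Ch^{-3}|\Phi|_{L_1(\Omega_2\cap B(P,\rho/2))}+C|\partial_n\Phi|_{C^{1/2}_h(\Gamma\cap B(P,\rho/2))}.
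\end{equation}
Let $B(z_0,\rho)\subset\Omega_1$ touch $\Gamma$ at $P$, and set $\chi=(4-|z-z_0|^2/\rho^2)_+^5$. Then $\Delta\chi\ge0$ in $\Omega_2$, and $\Delta\chi\ge c\rho^{-2}$ in $\Omega_2\cap B(P,\rho/2)$. Since $G\ge0$, Green's formula gives
$$h^{-3}|G|_{L_1(\Omega_2\cap B(P,\rho/2))}\le C\sup_{\Gamma\cap B(P,h)}(G/h+|\partial_nG|).$$
We insert this in \eqref{schauder} and use \eqref{G} and \eqref{curv}. This proves the first estimate in
\begin{equation}\label{gradG}
|\nabla G(P)|\le C\sup_{\Gamma\cap B(P,h)}\sqrt{\cos\alpha},\qquad |q|+h|q_s|\le C .
\end{equation}
It also bounds $h^2\kappa_s=\partial_sG$ in $C^{1/2}_h$. So $\Gamma$ is uniformly of class $C^{3,1/2}$ on the scale $h$, and the next Schauder estimate gives the second inequality.

\medskip\noindent
{\bf (d) Distribution of the normal.} By \eqref{G} and \eqref{gradG}, $h^2\alpha_{ss}$ and $h^3\alpha_{sss}$ are bounded. If $|\eps\kappa_s(s)|\ge\delta$, then $\alpha$ therefore increases by at least $c\delta^3$ on $[s-h,s+h]$. The total increase of $\alpha$ is $\pi$, so these $s$ form a set of length at most $Ch/\delta^3$. As $\int_\Gamma dy\le\pi$, it follows that
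\begin{equation}\label{small}
\int_\Gamma|\eps\kappa_s|\,dy\to0\quad\text{as }\eps\to0 .
\end{equation}
The function $\Xi=2(G_x-iG_y)-1$ is holomorphic in $\Omega_2$ and real on the walls. It tends to $\beta$ as $x\to\infty$ and to $-1$ as $x\to-\infty$. On $\Gamma$,
$$\Xi=\bar N^2-2i\eps\kappa_s\bar N,\qquad \im\Xi=2q\cos\alpha,\qquad
\tfrac12(\Xi+1)\,dz=(\eps\kappa_s+i\cos\alpha)\,ds .$$
For $j=0,1,2,\dots$, Cauchy's theorem for $\Xi^j(\Xi+1)/2$ yields
$$\im\int_\Gamma\Xi^j(\eps\kappa_s+i\cos\alpha)\,ds=\pi\lambda\beta^j .$$
Since $|\im\Xi^j|\le C_j\cos\alpha$ on $\Gamma$, \eqref{small} implies $\int_\Gamma\cos(2j\alpha)\,dy=\pi\lambda\beta^j+o(1)$. These are the moments of a Poisson kernel. We have arrived at the following statement.

\begin{thm}\label{geom}
Every convex finger satisfies \eqref{curv} and \eqref{nec}. For small $\eps$ it satisfies $d\ge c_0h$, \eqref{schauder} and \eqref{gradG}, with absolute constants. Along any sequence of convex fingers with $\eps\to0$ and widths tending to $\lambda\in(0,1]$, the image of the measure $dy$ under $\alpha$ converges weakly to
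\begin{equation}\label{poisson}
d{\sf P}=\frac{\lambda(1-\beta^2)}{|1-\beta e^{2i\alpha}|^2}\,d\alpha\quad\text{if }\lambda<1,\qquad
{\sf P}=\pi\delta_0\quad\text{if }\lambda=1 .
\end{equation}
\end{thm}

For $\lambda<1$, this is the distribution of the normal along the curve \eqref{ST}.

\section{Existence and the Two-Thirds Law}

\begin{thm}\label{exist}
Let $m\ge0$ and $\Sigma>0$. A convex finger satisfying \eqref{Sigma} exists if and only if $\Sigma<\eps_c$. For each such $\Sigma$ there is one whose curvature increases from the tail to the tip and whose width satisfies
\begin{equation}\label{law}
\min\Big\{\frac{\eps^{2/3}}{13},\frac1{2000}\Big\}\le\lambda-\frac12\le4\eps^{2/3}.
\end{equation}
\end{thm}

Necessity follows from \eqref{nec}, as $\Sigma\le\eps/\lambda\le\lambda\eps_c$. The rest of this section contains the construction.

\subsection{Transformation to a Strip}
For a finger, let $c=1-\lambda$. Up to a real constant, $\zeta=(\phi+i\psi)/c$ maps the upper half of $\Omega_2$ onto $\Pi=\{0<\im\zeta<\pi/2\}$, and the interface onto the negative axis. We call $\RR+i\pi/2$ the wall. With $\omega=dz/d\zeta$ and $\theta=\pi/2-\alpha$ we have, on the negative axis,
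\begin{equation}\label{strip}
N=ie^{-i\theta},\qquad N'=\kappa\omega,\qquad c+\eps\kappa'=\omega(1-N^{-2})/2 .
\end{equation}
Suppose that $N$ extends holomorphically to $\overline\Pi$ without zeros. At the wall point $t+i\pi/2$ we write
$$N=b(t)+ia(t),\qquad \kappa=u(t)+iv(t).$$
Since $\omega$ is real there, \eqref{strip} gives
$$b'=\omega u,\qquad a'=\omega v,\qquad \eps v'=\omega g(a,b),\qquad g(a,b):=\frac{ab}{(a^2+b^2)^2}.$$
We shall solve these equations with $b\ge0$, and then recover \eqref{strip}.

Let $X=e^{2\zeta}$. Given a nondecreasing continuous function $\theta\ge0$ on $[-\infty,0]$ with $\theta(0)=\pi/2$, define
$$\omega(\zeta)=\exp\Big(\frac1\pi\int_{[-\infty,0]}\log\frac{X-e^{2t}}{X-1}\,d\theta(t)\Big),$$
where $d\theta$ includes the atom $\theta(-\infty)$ at $-\infty$. Then $\re\omega>0$ in $\Pi$, $\arg\omega=-\theta$ on the negative axis, and $\omega\to1$ as $\re\zeta\to\infty$. Moreover,
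\begin{equation}\label{omega}
\begin{gathered}
|\omega|^2\le\frac{|X|+1}{|X-1|},\qquad \int_{-1}^0|\omega|\,dt\ge\frac1C,\\
1\le\omega(t)\le(1-e^{-2t})^{-1/2}\ \text{ for }t>0,\\
0<\omega\le1,\quad 0\le\omega'\le\omega\ \text{ on the wall}.
\end{gathered}
\end{equation}
The integral bound follows from Jensen's inequality, and the others are immediate. If the measures $d\theta$ converge weakly, then $\log|\omega|$ converges in $L_{1,loc}(\RR)$, and by the upper bound so does $|\omega|$. The positive function
$$Y(t)=\re\int_0^{\pi/2}\omega(t+ir)\,dr$$
equals $\pi/2$ for $t\ge0$, and $Y'=|\omega|\sin\theta$ for $t<0$.

\subsection{A Truncated Problem}
Fix $R>1$, and put $X_R=e^{-2R}$, $e(t)=(1-e^{-2(t+R)})^{1/2}$ and $\chi(t)=\min\{1,(R-t)_+\}$. Let $\cK$ be the closed convex set of pairs
$$(f,\theta)\in C^{3/4}[-R,R]\times C[-\infty,0]$$
such that $f\ge0$, $f(\pm R)=0$, and $\theta$ is nondecreasing from $0$ to $\pi/2$. We extend $f$ by zero and define
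\begin{gather*}
E(X)=1+\frac2\pi\int_{-R}^R\frac{X+X_R}{X+e^{2t}}\,\frac{f(t)}{e(t)}\,dt,\\
\kappa=A\int_{-\infty}^\zeta\Big(\frac X{X+X_R}\Big)^{1/2}E\,d\zeta,\qquad
N=i+\int_{-\infty}^\zeta\kappa\omega\,d\zeta .
\end{gather*}
The constant $A>0$ is fixed by $\int_{-\infty}^0\kappa|\omega|\,dt=\pi/2$. By the Plemelj--Privalov theorem, $f\mapsto E-1$ is bounded and linear into the space of bounded $C^{3/4}$-functions on the closed upper half plane. We have $E(-X_R)=1$, and $E\ge1$ for real $X\notin[-e^{2R},-X_R]$. On the wall,
\begin{equation}\label{wall}
\begin{aligned}
&u=b=0,\quad v'=A\,(|X|/(X_R-|X|))^{1/2}E&&\text{for }t<-R,\\
&u'=A\re E/e,\quad v'=Af&&\text{for }t>-R .
\end{aligned}
\end{equation}
Thus $v>0$, $a$ increases from $1$, $b>0$ immediately to the right of $-R$, and $u'\ge A$ for $t>R$. Cauchy's formula for $\kappa'/X$ in the slit plane gives
\begin{equation}\label{rep}
\kappa'(\zeta)=\frac2\pi\int_\RR\frac{v'(t)\,dt}{1+e^{2(t-\zeta)}},\qquad
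\kappa(\zeta)=\frac1\pi\int_\RR\log(1+e^{2(\zeta-t)})\,v'(t)\,dt .
\end{equation}
In particular, $0\le\kappa'\le2\kappa$ on the real axis. For $\nu\ge0$ we set
$$T_\nu(f,\theta)=\Big(\nu A^{-1}\chi\,\omega\,g(a,b_+),\ \int_{-\infty}^{\,\cdot}\kappa|\omega|\,dt\Big),$$
the first component being evaluated on the wall. On bounded subsets of $\cK$, the number $A$ lies between positive constants and the first component is uniformly Lipschitz. The second is equicontinuous, by \eqref{omega} and $\kappa(t)\le Ce^t$. Hence $T:[0,\infty)\times\cK\to\cK$ is completely continuous.

At a fixed point, $\theta'=\kappa|\omega|$. So $N=ie^{-i\theta}$ on the negative axis and $N(0)=1$. Since $\kappa$ increases,
\begin{equation}\label{angle}
1-\cos\theta(t)=\int_{-\infty}^t\kappa\,dY\le\kappa(0)Y(t),\qquad\text{in particular }\ \kappa(0)\ge2/\pi .
\end{equation}
A fixed point will be called {\em positive} if $b\ge0$. The construction depends on the next lemma.

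\begin{lem}\label{touch}
At a positive fixed point, $b>0$ on $(-R,\infty)$, and $v'$ is nondecreasing on $(-\infty,-R)$.
\end{lem}

\begin{proof}
Let $t_0\ge-R$ be a zero of $b$; then $u(t_0)=0$. Poisson's formula for $|\im\zeta|<\pi/2$ reads
$$\kappa(\zeta)=\frac1\pi\int_\RR\frac{u(t)\,dt}{\cosh(\zeta-t)} .$$
Write $v=v_1+v_2$, where $v_1$ is produced by $u_1=u1_{(-\infty,t_0)}$ and $v_2$ by $u-u_1$. For $t>t_0$,
$$W(t):=\int_{t_0}^tu=\frac b\omega+\int_{t_0}^t\frac{b\,\omega'}{\omega^2}\ge0 .$$
For $t<t_0$ we therefore have
$$v_2(t)=\frac1\pi\frac d{dt}\int_{t_0}^\infty\frac{W(r)\,dr}{\sinh(r-t)}=\sum_{j\ge0}c_je^{(2j+1)t},\qquad c_j\ge0 .$$
So $v_2''\ge v_2'\ge0$ there. The choice $t_0=-R$ proves the second assertion.

Suppose now that $t_0>-R$. By \eqref{omega}, $v_2'/\omega$ is nondecreasing. The function $u_1$ is nontrivial, has compact support, and belongs to $W^1_{3/2}(\RR)$. As $\hat v_1=i\tanh(\pi\xi/2)\hat u_1$, we also have $v_1\in W^1_{3/2}(\RR)$, and
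$$\int_{-R}^{t_0}uv_1'\,dt=-\frac1{2\pi}\int_\RR\xi\tanh(\pi\xi/2)|\hat u_1|^2\,d\xi<0 .$$
Next, $v_2'=v'-v_1'$ is integrable up to $t_0$, so $bv_2'\to0$ along a sequence $t\uparrow t_0$. Hence
$$\int_{-R}^{t_0}uv_2'\,dt=-\int_{-R}^{t_0}b\,(v_2'/\omega)'\,dt\le0 .$$
On the other hand, $g=\partial_b\Psi$, where $\Psi(a,b)=b^2/(2a(a^2+b^2))$ is nonincreasing in $a$ and vanishes for $b=0$. The fixed point equation gives
$$\int_{-R}^{t_0}uv'\,dt=\nu\int_{-R}^{t_0}\chi g\,b'\,dt=-\nu\int_{-R}^{t_0}(\chi'\Psi+\chi a'\partial_a\Psi)\,dt\ge0 .$$
The three inequalities contradict each other.
\end{proof}

\subsection{Continuation}
Fix $0<\nu_1<\nu_2$. Let $\cP$ be the closed set of all $(\nu,f,\theta)$ with $\nu\le\nu_2$ for which $(f,\theta)$ is a positive fixed point of $T_\nu$.

\medskip\noindent
{\bf Step 1.} $\cP$ is open in the set of all fixed points. Indeed, near a given element of $\cP$, \eqref{wall} yields $b>0$ on a common interval $(-R,-R+\delta]$. Choose $t_1>R$ with $u(t_1)>0$. By Lemma \ref{touch}, positivity of $b$ on $[-R+\delta,t_1]$ persists. Beyond $t_1$ we have $u>0$.

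\medskip\noindent
{\bf Step 2.} $\cP$ is bounded, hence compact. In this step constants depend on $R$ and $\nu_2$. We have $A\le C$, because $E\ge1$ for $X>0$, and $Af\le\nu/2$. So $AE$ is bounded on $(-X_R,0)$. By \eqref{wall} and \eqref{rep}, $\kappa$ is bounded on the wall over $[-R,R]$. The fixed point equation then bounds $Af$ in the Lipschitz norm.

It remains to bound $A$ from below. If $A\to0$ along a sequence, a subsequence of $AE$ converges in $C^{3/4}$ to some $E_\infty$ with $E_\infty(-X_R)=0$. The limit of $v'$ on $(-\infty,-R)$ is nonnegative and nondecreasing. By \eqref{wall} it tends to zero at $-R$, so it vanishes. Then $E_\infty\equiv0$ and $\kappa(0)\to0$, contrary to \eqref{angle}.

\medskip\noindent
{\bf Step 3.} The map $T_0$ takes its values in $\{f=0\}$. Its fixed points are positive by \eqref{wall}, and the linear homotopy to a constant map shows that their total index is $1$. We now apply Leray--Schauder continuation on convex sets \cite{GD} in a neighborhood isolating $\cP$. It follows that $\cP\cap\{\nu\ge\nu_1\}$ contains a compact connected set meeting both $\nu=\nu_1$ and $\nu=\nu_2$.

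\subsection{Removal of the Truncation}\label{limit}
Consider a sequence of positive fixed points with $R\to\infty$ and $1/\nu\to\eps\in(0,\eps_c)$. We show that a subsequence converges to a finger.

\medskip\noindent
{\bf (a) Compactness.} The normalization and \eqref{omega} bound $\kappa(-1)$, and hence $\kappa(0)\le e^2\kappa(-1)$. By \eqref{rep}, $\int_{-\infty}^0(1+|t|)v'\,dt\le C$. For $t>-R$ we have
$$0\le v'\le\nu/2,\qquad (v^2)'=2\nu\chi ga'\le\nu a'/a^2,$$
so that $v\le C$. By \eqref{rep}, $\kappa$ is bounded and equicontinuous on compact subsets of $\overline\Pi$. Along a subsequence, $d\theta$ converges weakly, while $\theta$, $\kappa$, $N=1+\int_0^\zeta\kappa\omega$ and $v'$ converge locally uniformly.

We keep the same letters for the limits. They satisfy $\theta'=\kappa|\omega|$, $N'=\kappa\omega$, $\eps v'=\omega g$, $0\le\kappa'\le2\kappa$ on $\RR$, \eqref{angle}, and the first formula in \eqref{rep}. Moreover,
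\begin{equation}\label{quadrant}
\re N\ge0,\quad \im N\ge0,\quad \re N+\im N\ge1\quad\text{in }\Pi .
\end{equation}
Indeed, before the limit these inequalities hold on $\partial\Pi$, and $N$ grows at most polynomially. If $\theta(-\infty)$ were positive, then $\omega$ and $Y$ would tend to zero at $-\infty$, contrary to \eqref{angle}. So $\theta(-\infty)=0$.

\medskip\noindent
{\bf (b) The interface condition.} The function $\omega(1-N^{-2})$ is bounded, by \eqref{omega}, \eqref{quadrant} and $N-1=O(|\zeta|^{1/2})$ at $\zeta=0$. Also $\im\kappa'$ is bounded, being the Poisson integral of $v'$. Thus $\omega(1-N^{-2})/2-\eps\kappa'$ has bounded imaginary part, and it is real on $\partial\Pi\setminus\{0\}$. It is therefore a real constant $c$, and \eqref{strip} holds in $\Pi$.

On the negative axis this reads $|\omega|\cos\theta=c+\eps\kappa'$. As $\kappa'(-\infty)=0$, we get $c\ge0$ and $\omega(t)\to c$ for $t\to-\infty$. Along the wall $\omega$ has a limit by monotonicity. By Lindel\"of's theorem, $\omega\to c$ uniformly as $\re\zeta\to-\infty$, and so $Y(-\infty)=c\pi/2$.

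If $c=0$, then $\eps\kappa^2/2-\sin\theta$ is a nonnegative constant. This would give
$$\frac\pi2=\int_0^{\pi/2}\frac{\sin\theta}\kappa\,d\theta\le I\sqrt{\eps/2},$$
which is excluded by $\eps<\eps_c$. Hence $c>0$. On the positive axis $N\to\infty$, $\omega\to1$, and $\kappa'$ increases to a finite limit $M\ge0$. Therefore
\begin{equation}\label{cM}
c+\eps M=1/2 .
\end{equation}

\medskip\noindent
{\bf (c) The finger.} The map $z=\int_0^\zeta\omega$ is univalent, since $\re\omega>0$. It sends the wall onto the line $y=\pi/2$ and the positive axis onto itself. The negative axis goes to a convex arc asymptotic to $y=\lambda\pi/2$, where $\lambda=1-c$. In arc length directed towards the tip, this arc solves the analytic system
$$\dot\theta=\kappa(t),\qquad \dot t=\cos\theta/(c+\eps\kappa'(t)),$$
which is reversible under $\theta\mapsto\pi-\theta$. Its reflection in the axis thus continues it analytically through the tip. Put $\phi=c\re\zeta-\eps\kappa(0)$. Integration of $x'=c+\eps\kappa'$ gives $\eps\kappa=x-\phi$ on $\Gamma$. Finally $\kappa(-\infty)=0$, because $\kappa|\omega|$ is integrable. So \eqref{far} holds, and we have a convex finger of width $\lambda$.

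\subsection{The Width}
We verify \eqref{law} for this finger. By \eqref{cM}, $\delta:=\lambda-1/2=\eps M$. The function $J=(N+1/N)/2$ is real on $\RR$, and $J(0)=1$. By \eqref{quadrant} and reflection it maps $|\im\zeta|<\pi/2$ into the right half plane. The Schwarz--Pick lemma and \eqref{strip} give
\begin{equation}\label{pick}
\kappa(c+\eps\kappa')=J'\le J\quad\text{on }\RR .
\end{equation}

\noindent
{\bf (a) Upper bound.} On the positive axis $\omega\ge1$, so $c+\eps\kappa'\ge(1-N^{-2})/2$. With $\kappa'\le2\kappa$ and \eqref{pick} we obtain
$$\delta\le\frac1{2N^2}+\eps\kappa'\le\frac1{2N^2}+2\eps N\,\frac{N^2+1}{N^2-1}.$$
Here $N$ takes every value in $(1,\infty)$. If $\eps^{2/3}\le1/8$, the choice $N=\eps^{-1/3}$ gives $\delta\le4\eps^{2/3}$. Otherwise this bound is trivial.

\medskip\noindent
{\bf (b) Lower bound.} We may assume $\delta\le1/4$, so that $c\ge1/4$. For $t>0$, \eqref{strip} and \eqref{omega} yield $1-N^{-2}\ge(1-2\delta)(1-e^{-2t})$, hence
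$$N^{-2}\le2\delta+e^{-2t}.$$
Let $L=\max\{1,M\}$. At $t=\log L$, \eqref{pick} gives $J\le L$ and $\kappa\le4L$. Since $\kappa'\le L$ and $J'\le\kappa/2$, we have $N\le2J\le26L$ at $t=4+\log L$. Therefore
$$2\delta L^2\ge26^{-2}-e^{-8}>1/1000 .$$
If $L=1$, then $\delta>1/2000$. If $L=\delta/\eps$, then $\delta>\eps^{2/3}/13$.

\medskip\noindent
{\bf (c) The range of $\Sigma$.} Fix $0<\eps_1<\eps_2<\eps_c$. For each $R$, take the connected set of Step 3 with $[\nu_1,\nu_2]=[1/\eps_2,1/\eps_1]$. Map it into the plane by
$$\eps=1/\nu,\qquad \lambda=1-\big[\omega(1-N^{-2})/2-\eps\kappa'\big]_{\zeta=1}.$$
The images are uniformly bounded continua. Along a sequence $R\to\infty$ they converge in the Hausdorff metric to a continuum joining $\eps=\eps_1$ to $\eps=\eps_2$. By Subsection \ref{limit}, each of its points $(\eps,\lambda)$ belongs to a finger as above. At the first end $\Sigma\le2\eps_1$. At the second end \eqref{nec} shows that $\lambda\to1$, and hence $\Sigma\to\eps_c$, as $\eps_2\to\eps_c$. The intermediate value theorem completes the proof of Theorem \ref{exist}. \qed

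\section{Instability of Wide Fingers}

\subsection{Linearization}
Displace a convex finger by $e^{\Lambda t}\eta\,n$, and perturb the potentials by $e^{\Lambda t}\Phi_j$. The variations of $\kappa$ and $x$ are $-\eta_{ss}-\kappa^2\eta$ and $\eta\cos\alpha$. Since $\partial_n\phi=0$, the linearization of \eqref{evol} is
\begin{equation}\label{lin}
\begin{aligned}
\Delta\Phi_j&=0&&\text{in }\Omega_j,\\
\partial_y\Phi_2&=0&&\text{on }\partial\Omega,\\
\Lambda\eta=-\partial_n\Phi_1&=-\partial_n\Phi_2+(q\eta)_s&&\text{on }\Gamma,\\
\eps(\eta_{ss}+\kappa^2\eta)+\eta\cos\alpha&=\Phi_2-m\Phi_1&&\text{on }\Gamma .
\end{aligned}
\end{equation}
We call $\Lambda$ an {\em eigenvalue} if \eqref{lin} has a solution with $0\ne\eta\in H^1(\Gamma)$ and $\nabla\Phi_j\in L_2(\Omega_j)$. Such solutions are smooth by elliptic regularity. Eigenvalues are counted with their algebraic multiplicity for the linear pencil \eqref{form} below, with $t=0$.

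\begin{thm}\label{instab}
Let $m\ge0$ and $\tau\in(0,1/2)$. There are $\eps_0,c>0$ such that every convex finger with $\eps\le\eps_0$ and $\lambda\ge1/2+\tau$ has at least $c\,\eps^{-1/2}$ eigenvalues in the half plane
$$\re\Lambda>(1-\tau)\,\frac2{3\sqrt3}\,\frac{(2\lambda-1)^{3/4}}{(1+m)\sqrt\eps}.$$
In particular, any sequence of convex fingers with $\eps\to0$ and without eigenvalues in $\re\Lambda>0$ satisfies $\limsup\lambda\le1/2$.
\end{thm}

The proof is by contradiction and occupies the rest of the section. We rescale the spectral parameter by $\mu=(1+m)h\Lambda$. If the theorem fails, there is a sequence of convex fingers with $h\to0$, and with widths tending to some $\lambda\in(1/2,1]$, such that
\begin{equation}\label{few}
\text{the number of eigenvalues with }\re\mu>\mu_-\text{ is }o(1/h).
\end{equation}
Here, with $\beta=2\lambda-1\in(0,1]$ referring to the limit,
$$\mu_*=\frac2{3\sqrt3}\,\beta^{3/4},\qquad \mu_-=(1-\tau/2)\mu_* .$$
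All limits are taken along this sequence, and constants do not depend on $h$.

\subsection{The Eigenvalue Problem}
For $f\in L_2(\Gamma)$, let $\cN_jf$ denote the solution with finite Dirichlet integral, if there is one, of
$$(\nabla\cN_jf|\nabla\Psi)_{\Omega_j}=\int_\Gamma f\bar\Psi\,ds\quad
\text{for all }\Psi\in H^1(\Omega_j)\text{ with bounded support}.$$
The ends of $\Omega_j$ are bi-Lipschitz to half strips. So the gradients of these $\Psi$ are dense among all square integrable gradients, and $\cN_jf$ is unique up to a constant. It exists in particular if $f$ has compact support and mean zero.

Let $\cV$ be the Hilbert space of those $\eta\in H^1(\Gamma)$ for which $\cN_2\eta$ exists, and also $\cN_1\eta$ if $m>0$. Writing $|\cdot|$ for the norm of $L_2(\Gamma)$, we set
\begin{gather*}
[\eta,\zeta]=\frac{(\nabla\cN_2\eta|\nabla\cN_2\zeta)_{\Omega_2}+m(\nabla\cN_1\eta|\nabla\cN_1\zeta)_{\Omega_1}}{(1+m)h},\\
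\|\eta\|^2=[\eta,\eta]+|\eta|^2+h^2|\eta_s|^2 .
\end{gather*}

Extend $f\in H^1(\Gamma)$ into $\Omega_2$ constantly along normals, and cut off at the distance $\rho$ of Section 2(c). By Theorem \ref{geom}, the extension ${\sf E}f$ vanishes near the walls and satisfies
$$|\nabla{\sf E}f|^2_{L_2(\Omega_2)}\le Ch^{-1}(|f|^2+h^2|f_s|^2).$$
Testing the equation for $\cN_2\eta$ with ${\sf E}\eta$ gives
\begin{equation}\label{interp}
|\eta|^2\le C[\eta,\eta]^{1/2}\|\eta\|,\quad\text{hence}\quad \|\eta\|^2\le C([\eta,\eta]+h^2|\eta_s|^2).
\end{equation}
We also have
\begin{equation}\label{pot}
|\nabla\cN_2(q\eta)_s|_{L_2(\Omega_2)}\le Ch^{-1/2}\|\eta\|,\qquad |\nabla\cN_2\eta|_{L_2(\Gamma)}\le C\|\eta\| .
\end{equation}
For the first bound, write $\int_\Gamma(q\eta)_s\bar\Psi\,ds=\pm(\nabla^\perp{\sf E}(q\eta)|\nabla\Psi)_{\Omega_2}$ and use \eqref{gradG}. For the second, apply \eqref{schauder} to $\cN_2\eta$ minus its local mean, use Poincar\'e's inequality and $H^1\hookrightarrow C^{1/2}$, and sum the squares along $\Gamma$.

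Let $\delta\in(0,1/2)$; it will be fixed below. Let $x_\delta$ be the smallest abscissa on the arc $\{\cos\alpha\ge\delta\}$, and define the {\em front}
$$\Gamma_\delta=\Gamma\cap\{x\ge x_\delta-\sqrt h\}.$$
Its length is at most $\pi/\delta+C\sqrt h$. We add a damping of strength $t\ge0$ on the front, and consider the bounded form on $\cV$
\begin{equation}\label{form}
\begin{aligned}
{\sf a}_{\mu,t}(\eta,\zeta)=\mu[\eta,\zeta]
&+\int_\Gamma\big(\eps\eta_s\bar\zeta_s+(t1_{\Gamma_\delta}-\eps\kappa^2-\cos\alpha)\eta\bar\zeta\,\big)\,ds\\
&+\int_\Gamma q\eta\,\partial_s\overline{\cN_2\zeta}\,ds .
\end{aligned}
\end{equation}
The associated operator from $\cV$ to its antidual is called $A_{\mu,t}$. The last integral equals $-(\nabla\cN_2(q\eta)_s|\nabla\cN_2\zeta)_{\Omega_2}$. Put
\begin{equation}\label{Phi}
\Phi_1=-\Lambda\cN_1\eta,\qquad \Phi_2=\Lambda\cN_2\eta-\cN_2(q\eta)_s .
\end{equation}
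These functions solve the first three lines of \eqref{lin}. For $\zeta$ with compact support and mean zero,
\begin{equation}\label{strong}
{\sf a}_{\mu,t}(\eta,\zeta)=\big\langle-\eps\eta_{ss}+(t1_{\Gamma_\delta}-\eps\kappa^2-\cos\alpha)\eta+\Phi_2-m\Phi_1,\ \bar\zeta\,\big\rangle .
\end{equation}
After adjusting the constant in $\Phi_2$, each element of the kernel of $A_{\mu,0}$ thus solves \eqref{lin}.

\subsection{Coercivity}
\noindent
{\bf (a)} {\em Large $\mu$.} By \eqref{curv}, \eqref{gradG} and \eqref{pot},
$$\re{\sf a}_{\mu,t}(\eta,\eta)\ge\re\mu\,[\eta,\eta]+h^2|\eta_s|^2-C|\eta|\,\|\eta\| .$$
In view of \eqref{interp}, there are $\mu_+\ge1$ and $c>0$ with
\begin{equation}\label{coera}
\re{\sf a}_{\mu,t}(\eta,\eta)\ge c\|\eta\|^2\quad\text{for }\re\mu\ge\mu_+,\ t\ge0 .
\end{equation}

\medskip\noindent
{\bf (b)} {\em Large damping.} We show that the transport term is almost skew-symmetric behind the front. Let $\chi(x)$ equal $1$ for $x\le x_\delta-\sqrt h$, vanish for $x\ge x_\delta$, and be linear in between. For $\Phi=\cN_2\eta$, Rellich's identity with the field $\chi{\sf e}_1$ reads
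$$\re\int_\Gamma\chi\eta\bar\Phi_x\,ds+\frac12\int_\Gamma\chi|\nabla\Phi|^2\cos\alpha\,ds
=\frac12\int_{\Omega_2}\chi'(|\Phi_x|^2-|\Phi_y|^2)\,d(x,y).$$
The walls do not contribute, and neither do the ends, since $\nabla\Phi\in L_2$. With \eqref{pot} we obtain
$$\Big|\re\int_\Gamma\chi\eta\bar\Phi_x\,ds\Big|\le C(\delta+\sqrt h)\|\eta\|^2 .$$
On $\Gamma$ we have $q\partial_s=\nabla\phi\cdot\nabla=\chi\partial_x+((1-\chi){\sf e}_1-\nabla G)\cdot\nabla$. By \eqref{gradG}, the last vector field is bounded on $\Gamma_\delta$ and is $O(\sqrt\delta)$ off $\Gamma_\delta$. Also, $\eps\kappa^2+\cos\alpha\le3\delta$ off $\Gamma_\delta$. For $\re\mu\ge\mu_-$ this gives
$$\re{\sf a}_{\mu,k}(\eta,\eta)\ge\big(c\mu_--C\sqrt\delta-C\sqrt h\big)\|\eta\|^2
+k|\eta|^2_{L_2(\Gamma_\delta)}-C|\eta|_{L_2(\Gamma_\delta)}\|\eta\|,$$
with $c,C$ independent of $\delta$ and $k$. We now fix $\delta<\min\{\mu_-,\sqrt\beta\}$ small enough, and then $k\ge1$ large enough, so that for small $h$ and a new $c>0$
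\begin{equation}\label{coerb}
\re{\sf a}_{\mu,k}(\eta,\eta)\ge c\|\eta\|^2\quad\text{for }\re\mu\ge\mu_- .
\end{equation}

\subsection{The Determinant}
Evaluation $\delta_s$ at a point of $\Gamma$ has norm at most $Ch^{-1/2}$ on $\cV$. Hence the restriction $\iota:\cV\to L_2(\Gamma_\delta)$ is a Hilbert--Schmidt operator whose squared Hilbert--Schmidt norm is at most $C/h$. In the ranges of \eqref{coera} and \eqref{coerb}, the operator
$$\cG_{\mu,t}=\iota A_{\mu,t}^{-1}\iota^*$$
therefore has trace norm at most $C/h$. Consequently,
$$D(\mu)=\det(I-k\,\cG_{\mu,k})$$
is holomorphic for $\re\mu>\mu_-$, and there
\begin{equation}\label{upper}
h\log|D(\mu)|\le C .
\end{equation}
Since $A_{\mu,0}=A_{\mu,k}-k\iota^*\iota$, its zeros are the points where $A_{\mu,0}$ has a kernel, and their orders are the algebraic multiplicities.

Let $\re\mu>\mu_+$. The resolvent identity gives $\cG_{\mu,k}(I-t\cG_{\mu,k})^{-1}=\cG_{\mu,k-t}$ for $0\le t\le k$. Hence
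\begin{equation}\label{logdet}
\log D(\mu)=-\int_0^k{\rm tr}\,\cG_{\mu,t}\,dt=-\int_0^k\!\int_{\Gamma_\delta}(A_{\mu,t}^{-1}\delta_s)(s)\,ds\,dt .
\end{equation}
The last integrand is bounded by $C/h$. We determine its limit by a blow-up.

Call $s$ {\em regular} if $\cos\alpha(s)\ge\delta$, its distance to the walls is at least $\sqrt h$, and $\alpha(s+\sqrt h)-\alpha(s-\sqrt h)\le h^{1/4}$. The integral of this increment over $\Gamma$ equals $2\pi\sqrt h$. So the other points of $\Gamma_\delta$ have total length $O(h^{1/4})$.

\begin{lem}\label{blow}
Fix $\re\mu>\mu_+$ and $t\ge0$. Uniformly over regular points $s$,
$$h\,(A_{\mu,t}^{-1}\delta_s)(s)=\frac1{2\pi}\int_\RR
\frac{d\xi}{\mu/|\xi|+\xi^2+t-e^{-i\alpha(s)\,{\rm sgn}\,\xi}}+o(1).$$
\end{lem}

\begin{proof}
It suffices to treat a sequence of regular points $s$ with $\alpha(s)\to\alpha_0$. Let $z(s)$ be their positions. Let $\eta=A_{\mu,t}^{-1}\delta_s$, so that $\|\eta\|\le Ch^{-1/2}$, and define $\Phi_j$ by \eqref{Phi}. Set
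$$w(r)=h\,\eta(s+hr),\qquad \Psi_j(z)=h\,\Phi_j(z(s)+hz).$$
Then $w$ is bounded in $H^1(\RR)$. By \eqref{pot}, the $\Psi_j$ have bounded Dirichlet integrals.

By regularity of $s$ and \eqref{gradG}, the rescaled arcs converge in $C^3_{loc}$ to a line with normal $e^{i\alpha_0}$. Thus $\eps\kappa^2\to0$ and $q\to-\sin\alpha_0$ locally uniformly. The walls and the endpoints of $\Gamma_\delta$ move to infinity. The rescaled phases converge to the two half planes, since $\Omega_1$ is convex and contains the horizontal half line to the left of each of its points.

After subtracting constants from $\Psi_j$ and passing to a subsequence, $w$ and $\Psi_j$ converge weakly in $H^1_{loc}$, and $w$ converges locally uniformly. We pass to the limit in the weak Neumann problems and in \eqref{strong}. The limits $\Psi_j$ are harmonic with finite Dirichlet integrals, $w\in H^1(\RR)$, and on the line
\begin{gather*}
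\frac\mu{1+m}\,w=-\partial_n\Psi_1=-\partial_n\Psi_2-w'\sin\alpha_0,\\
-w''+(t-\cos\alpha_0)w+\Psi_2-m\Psi_1=\delta_0+{\rm const}.
\end{gather*}
For $\xi\ne0$, $\partial_n$ acts on $\hat\Psi_1$ as $|\xi|$ and on $\hat\Psi_2$ as $-|\xi|$. Hence
$$\big(\mu/|\xi|+\xi^2+t-\cos\alpha_0+i\sin\alpha_0\,{\rm sgn}\,\xi\big)\,\hat w=1 .$$
This determines $w$, and $w(0)$ is the asserted integral.
\end{proof}

We insert Lemma \ref{blow} in \eqref{logdet}, write $ds=dy/\cos\alpha$, and apply Theorem \ref{geom}. The measure ${\sf P}$ is even and does not charge $\{\cos\alpha=\delta\}$. For $\re\mu>\mu_+$ we conclude that $h\log D$ converges boundedly to
\begin{equation}\label{F}
F(\mu)=-\frac1\pi\int_{\cos\alpha\ge\delta}\int_0^\infty\!\!\int_0^k
\frac{\xi\,dt\,d\xi}{\mu+\xi^3+(t-e^{i\alpha})\xi}\ \frac{d{\sf P}}{\cos\alpha}.
\end{equation}

\subsection{Unstable Eigenvalues}
\noindent
{\bf (a)} {\em Assumption \eqref{few} implies that $F'$ extends holomorphically to $\re\mu>\mu_-$.}

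In this half plane the functions $h\log|D|$ are subharmonic and bounded above by \eqref{upper}. They converge to $\re F$ for $\re\mu>\mu_+$. Recall that a sequence of subharmonic functions on a domain, locally bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L_{1,loc}$ \cite[Theorem 4.1.9]{Ho}. Here the second alternative holds; let $u$ be the limit. The Laplacian of $h\log|D|$ is $2\pi h$ times the counting measure of the zeros of $D$, and tends to zero by \eqref{few}. So $u$ is harmonic, and $2\partial_\mu u$ is the required extension.

\medskip\noindent
{\bf (b)} {\em $F'$ is singular at $\mu_*$.} Let
$$H(\mu,N)=\int_0^\infty\frac{d\xi}{\mu+\xi^3-N\xi}.$$
This function is holomorphic in both variables where $\re\mu>\frac2{3\sqrt3}(\re N)_+^{3/2}$. Differentiation of \eqref{F} gives
$$\pi F'(\mu)=\int_{\cos\alpha\ge\delta}H(\mu,e^{i\alpha})\frac{d{\sf P}}{\cos\alpha}
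-\int_{\cos\alpha\ge\delta}H(\mu,e^{i\alpha}-k)\frac{d{\sf P}}{\cos\alpha}.$$
As $k\ge1$, the second integral is holomorphic for $\re\mu>0$. If $\lambda=1$, the first one equals $\pi H(\mu,1)$. If $\lambda<1$, then by \eqref{poisson}, with $N=e^{i\alpha}$,
$$\frac{d{\sf P}}{\cos\alpha}=\frac{2\lambda(1-\beta^2)\,N^2\,dN}{i\,(1+N^2)(1-\beta N^2)(N^2-\beta)}.$$
For $\re\mu>\mu_+$ we move the path of integration from the arc to its chord $\re N=\delta$. Since $\delta<\sqrt\beta<1$, exactly one pole is crossed, namely $N=\sqrt\beta$. This is where $\lambda>1/2$ is used. As $1+\beta=2\lambda$, the pole contributes $\pi\sqrt\beta\,H(\mu,\sqrt\beta)$. The integral over the chord is holomorphic for $\re\mu>\delta$. In both cases we arrive at
\begin{equation}\label{flat}
F'(\mu)=\sqrt\beta\int_0^\infty\frac{d\xi}{\mu+\xi^3-\sqrt\beta\,\xi}+F_0(\mu),
\end{equation}
with $F_0$ holomorphic for $\re\mu>\mu_-$.

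By the identity theorem, the extension found in {\bf(a)} satisfies \eqref{flat} for $\re\mu>\mu_*$. But $\mu_*=\max_{\xi>0}(\sqrt\beta\,\xi-\xi^3)$, so the integral in \eqref{flat} tends to infinity as $\mu\downarrow\mu_*$. Since $\mu_*>\mu_-$, this contradicts {\bf(a)}, and Theorem \ref{instab} is proved. \qed

\medskip
Formula \eqref{flat} has a simple meaning. As far as the singularities of $F$ to the right are concerned, a finger of width $\lambda>1/2$ behaves like a flat Rayleigh--Taylor unstable interface of length $\pi\sqrt{2\lambda-1}$ with driving force $\sqrt{2\lambda-1}$. This effective interface disappears at $\lambda=1/2$.

\begin{thebibliography}{99}

\bibitem{Alm} R.~Almgren, {\em Crystalline Saffman--Taylor fingers}. SIAM J. Appl. Math. {\bf 55}, 1511--1535 (1995).

\bibitem{Ben} D.~Bensimon, {\em Stability of viscous fingering}. Phys. Rev. A {\bf 33}, 1302--1308 (1986).

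\bibitem{BPS} D.~Bensimon, P.~Pelc\'e, B.~I.~Shraiman, {\em Dynamics of curved fronts and pattern selection}. J. Physique {\bf 48}, 2081--2087 (1987).

\bibitem{Cha} S.~J.~Chapman, {\em On the r\^ole of Stokes lines in the selection of Saffman--Taylor fingers with small surface tension}. European J. Appl. Math. {\bf 10}, 513--534 (1999).

\bibitem{CDHPP} R.~Combescot, T.~Dombre, V.~Hakim, Y.~Pomeau, A.~Pumir, {\em Shape selection of Saffman--Taylor fingers}. Phys. Rev. Lett. {\bf 56}, 2036--2039 (1986).

\bibitem{DH} T.~Dombre, V.~Hakim, {\em Saffman--Taylor fingers and directional solidification at low velocity}. Phys. Rev. A {\bf 36}, 2811--2817 (1987).

\bibitem{GGHPS} F.~Gancedo, E.~Garc\'ia-Ju\'arez, S.~V.~Haziot, N.~Patel, R.~M.~Strain, {\em Nonlinear stability of 3D Muskat bubbles}. arXiv:2609.30197.

\bibitem{GGPS} F.~Gancedo, E.~Garc\'ia-Ju\'arez, N.~Patel, R.~M.~Strain, {\em Global regularity for gravity unstable Muskat bubbles}. Mem. Amer. Math. Soc. {\bf 292} (2023).

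\bibitem{GD} A.~Granas, J.~Dugundji, {\em Fixed Point Theory}. Springer, New York 2003.

\bibitem{HL} D.~C.~Hong, J.~S.~Langer, {\em Analytic theory of the selection mechanism in the Saffman--Taylor problem}. Phys. Rev. Lett. {\bf 56}, 2032--2035 (1986).

\bibitem{Ho} L.~H\"ormander, {\em The Analysis of Linear Partial Differential Operators I}. Springer, Berlin 1983.

\bibitem{KL} D.~A.~Kessler, H.~Levine, {\em Discrete set selection of Saffman--Taylor fingers}. Phys. Fluids {\bf 30}, 1246--1251 (1987).

\bibitem{MS} J.~W.~McLean, P.~G.~Saffman, {\em The effect of surface tension on the shape of fingers in a Hele-Shaw cell}. J. Fluid Mech. {\bf 102}, 455--469 (1981).

\bibitem{PSW} J.~Pr\"uss, G.~Simonett, M.~Wilke, {\em The Rayleigh--Taylor instability for the Verigin problem with and without phase transition}. arXiv:1801.06156.

\bibitem{ST} P.~G.~Saffman, G.~I.~Taylor, {\em The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid}. Proc. Roy. Soc. London Ser. A {\bf 245}, 312--329 (1958).

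\bibitem{Shr} B.~I.~Shraiman, {\em Velocity selection and the Saffman--Taylor problem}. Phys. Rev. Lett. {\bf 56}, 2028--2031 (1986).

\bibitem{Sj} J.~Sj\"ostrand, {\em A trace formula and review of some estimates for resonances}. In: Microlocal Analysis and Spectral Theory, 377--437. Kluwer, Dordrecht 1997.

\bibitem{Su} J.~Su, {\em On the existence of finger solutions in Hele-Shaw equation}. Nonlinearity {\bf 14}, 153--166 (2001).

\bibitem{Tan} S.~Tanveer, {\em Analytic theory for the linear stability of the Saffman--Taylor finger}. Phys. Fluids {\bf 30}, 2318--2329 (1987).

\bibitem{TX} S.~Tanveer, X.~Xie, {\em Analyticity and nonexistence of classical steady Hele-Shaw fingers}. Comm. Pure Appl. Math. {\bf 56}, 353--402 (2003).

\bibitem{VB} J.-M.~Vanden-Broeck, {\em Fingers in a Hele-Shaw cell with surface tension}. Phys. Fluids {\bf 26}, 2033--2034 (1983).

\bibitem{XT} X.~Xie, S.~Tanveer, {\em Rigorous results in steady finger selection in viscous fingering}. Arch. Ration. Mech. Anal. {\bf 166}, 219--286 (2003).

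\bibitem{YT} J.~Ye, S.~Tanveer, {\em Global existence for a translating near-circular Hele-Shaw bubble with surface tension}. arXiv:0907.2054.

\end{thebibliography}
\end{document}
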